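\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{observation}[equation]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dr}{\,\frac{dr}{r}}

\begin{document}

\title{Carleson's $\eps^2$ conjecture in parabolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a parabolic version of Carleson's $\eps^2$ conjecture in all dimensions. Given two arbitrary disjoint Borel sets in space-time, the points at which their time slices approach complementary half-spaces at a square Dini rate lie, up to a null set, on countably many regular Lip(1,1/2) graphs. For open sets with Ahlfors regular boundary only the sizes of the slices matter. We show that the boundary is parabolic uniformly rectifiable, with corkscrews on both sides, if and only if backward Brownian motion started on the boundary is found inside with probability $1/2$, up to an error whose square is a Carleson measure. We also characterize rectifiable sets of tangent points, and we show that the deficit in Caffarelli's monotonicity formula can be used in all of these results.
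\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A central theme in the work of G. David and S. Semmes \cite{DS1,DS2} is that very different square functions detect the same rectifiable sets. One of the most elementary square functions is due to Carleson, see \cite{BCGJ}. Given a Jordan curve, his coefficient $\eps(x,r)$ measures how far the longest arcs of $\partial B(x,r)$ in the two complementary domains are from having length $\pi r$. The following results are known in Euclidean space.
\begin{itemize}
\item Up to a set of zero length, $\int_0^1\eps(x,r)^2\,dr/r$ is finite exactly at the tangent points of the curve. This was Carleson's conjecture, and its proof was completed by B. Jaye, X. Tolsa and M. Villa \cite{JTV}.
\item In all dimensions, square Dini closeness to complementary hemispheres implies rectifiability, and under the capacity density condition tangent points are characterized by the deficit in the Friedland--Hayman inequality. This is due to I. Fleschler, Tolsa and Villa \cite{FTV1,FTV2}.
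\item For Ahlfors regular boundaries, the corresponding Carleson conditions characterize two-sided corkscrew open sets, by work of E. Casey, Tolsa and Villa \cite{CTV}.
\end{itemize}

The purpose of this paper is to establish all three results in the geometry of the heat equation. There the role of Lipschitz graphs is played by \emph{regular} Lip(1,1/2) graphs, which have half a time derivative in BMO. Parabolic uniform rectifiability was introduced in \cite{HLN,HLN1}. S. Bortz, J. Hoffman, S. Hofmann, J. L. Luna Garc\'ia and K. Nystr\"om characterized it by coronizations and by big pieces squared of regular graphs \cite{B1,B2}, and further characterizations are given in \cite{BHHW,BHS}. It is observed in \cite{B1} that, unlike in the Euclidean theory, the bilateral weak geometric lemma does not imply it; see also \cite{HHM}. Neither corkscrews nor tangents imply rectifiability by regular graphs, see Observation \ref{obs}. The extra half derivative must therefore come from the square function itself.

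We write $X=(x,t)$ and $Y=(y,s)$ for points of $\RR^n\times\RR$, $n\ge1$. Balls and distances refer to $\|X\|=\max\{|x|,|t|^{1/2}\}$. We put $d=n+1$, and $\HH^d$ is the corresponding Hausdorff measure. A set is \emph{parabolic rectifiable} if $\HH^d$-almost all of it is covered by countably many regular graphs.

Let $\Omega^+,\Omega^-\subset\RR^{n+1}$ be disjoint Borel sets, with time slices $\Omega^\pm_\tau\subset\RR^n$. We replace the sphere of radius $r$ about $X$ by the slice at time $t-r^2$, equipped with the probability measure
\[
d\gamma_{x,r}(y)=(4\pi r^2)^{-n/2}e^{-|y-x|^2/4r^2}\,dy .
\]
With $H^\pm=\{y:\pm(y-x)\cdot\nu>0\}$, we define
\begin{align*}
b(X,r)&=\big|\gamma_{x,r}(\Omega^+_{t-r^2})-\gamma_{x,r}(\Omega^-_{t-r^2})\big|,\\
\eps(X,r)&=\min_{|\nu|=1}\gamma_{x,r}\big((H^+\setminus\Omega^+_{t-r^2})\cup(H^-\setminus\Omega^-_{t-r^2})\big).
\end{align*}
If $\Omega^\pm$ are open we also define $a(X,r)=\min\{1,\lambda^++\lambda^--2\}$, where
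\[
\lambda^\pm=\inf\Big\{2r^2\int|\nabla v|^2\,d\gamma_{x,r}:\ v\in C_c^\infty(\Omega^\pm_{t-r^2}),\ \int v^2\,d\gamma_{x,r}=1\Big\}.
\]
The inequality $a\ge0$ is the reason for Caffarelli's two-phase monotonicity formula \cite{Ca,CS}. The three coefficients are Borel functions of $(X,r)$. Clearly $b\le2\eps$, and we shall see that $\eps^2\lesssim a$.

\begin{theorem}\label{T1}
Let $\Omega^\pm$ be disjoint Borel sets. Then
\[
\Big\{X:\int_0^1\eps(X,r)^2\dr<\infty\Big\}
\]
is parabolic rectifiable. Moreover, there are $\delta,C>0$, depending only on $n$, such that for every ball $B$ of radius $R$ and every $0<\varrho<R$, the set $\{X\in B:\int_0^R\eps(X,r)^2\,dr/r\le\delta\}$ can be covered by $C(R/\varrho)^d$ balls of radius $\varrho$.
\end{theorem}

No measure is given in advance, and the half-spaces in different slices need not be related. If the boundary is regular in the sense of Definition \ref{defUR}, we can ignore the shapes of the slices altogether.

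\begin{theorem}\label{T2}
Let $\Omega^\pm$ be disjoint open sets such that $\Sigma=\RR^{n+1}\setminus(\Omega^+\cup\Omega^-)$ is $d$-regular, and let $\sigma=\HH^d|_\Sigma$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\Sigma$ is parabolic uniformly rectifiable, and there is $c>0$ such that every ball $B(X,r)$, $X\in\Sigma$, contains a ball of radius $cr$ in $\Omega^+$ and one in $\Omega^-$.
\item[(ii)] $a(X,r)\,d\sigma\,dr/r$ is a Carleson measure.
\item[(iii)] $\eps(X,r)^2\,d\sigma\,dr/r$ is a Carleson measure.
\item[(iv)] $b(X,r)^2\,d\sigma\,dr/r$ is a Carleson measure.
\end{enumerate}
\end{theorem}

Here a Carleson measure is one that gives mass at most $CR^d$ to each set $B(X,R)\times(0,R)$. Condition (iv) involves only the probability that a backward Brownian path from $X$ is in $\Omega^+$ after time $r^2$. In Euclidean space, corkscrews on both sides of a regular set already imply uniform rectifiability \cite{DJ}. As this fails here, the implication from (iv) to (i) needs a different argument.

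We call $X$ a \emph{tangent point} if there is a unit vector $\nu\in\RR^n$ such that for each $\vartheta>0$ there is $r>0$ with
$\{Y\in B(X,r):\pm(y-x)\cdot\nu>\vartheta\|Y-X\|\}\subset\Omega^\pm$.

\begin{theorem}\label{T3}
Let $\Omega^\pm$ be disjoint open sets and let $E$ be a Borel set. Consider the following statements.
\begin{enumerate}
\item[(i)] $E$ is parabolic rectifiable and $\HH^d$-a.e. point of $E$ is a tangent point.
\item[(ii)] $\int_0^1a(X,r)\,dr/r<\infty$ for $\HH^d$-a.e. $X\in E$.
\item[(iii)] $\int_0^1\eps(X,r)^2\,dr/r<\infty$ for $\HH^d$-a.e. $X\in E$.
\item[(iv)] $\int_0^1b(X,r)^2\,dr/r<\infty$ for $\HH^d$-a.e. $X\in E$.
\end{enumerate}
Each statement implies the next. The first three are equivalent if
\begin{equation}\label{thick}
|B(Y,r)\setminus\Omega^\pm|\ge cr^{n+2}\quad\text{whenever }Y\notin\Omega^\pm,\ 0<r<1.
\end{equation}
All four are equivalent if $\Sigma=\RR^{n+1}\setminus(\Omega^+\cup\Omega^-)$ is $d$-regular and $E\subset\Sigma$.
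\end{theorem}

Some hypothesis is needed to return to (i). If we remove the sets $\{2^{-k}\le|x_n|\le2^{1-k},\ t\in4^{-k}\mathbb Z\}$, $k\in\mathbb Z$, from the half-spaces $\{\pm x_n>0\}$, then only countably many slices change, but no tangent points remain.

The proofs exploit the fact that nearby points look at the \emph{same} time slices, whereas in Euclidean space they look at different spheres. This converts $\eps$ directly into flatness (Lemma \ref{twopoint}). The passage from flatness to a graph is a stopping time argument of a familiar kind, see \cite{DS1,Le,DT,AT}, and the use of discrete measures to obtain covering bounds follows \cite{NV}. Parabolic rectifiability criteria in terms of $\beta$-numbers were recently proved by R. Koirala \cite{Koi} and by Bortz, Gurung, Hidalgo-Palencia and Hyde \cite{BGHH}. We claim no novelty for this step, but we give a direct proof of the form we need. For the coefficient $b$, we use the analyticity of caloric functions to find flat cubes, and then show that flatness improves. For the coefficient $a$, we prove a two-sided stability estimate for the Gaussian Friedland--Hayman inequality. On the sphere, sharp lower bounds for the deficit are due to Allen, Kriventsov and Neumayer \cite{AKN1} and to \cite{FTV2}; see \cite{AKN2} for an application to rectifiability.

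Section \ref{prelim} contains preliminaries, and Theorem \ref{T1} is proved in Section \ref{secT1}. Theorems \ref{T2} and \ref{T3} are proved in Sections \ref{secUR} and \ref{sectan}. The proof of the stability estimate is postponed to Appendix \ref{app}.

\section{Preliminaries}\label{prelim}

The letters $c,C$, and the constants implicit in $\lesssim$ and $\approx$, depend only on $n$ and on the constants in the hypotheses at hand. The symbols $\nabla$ and $\Delta$ act on spatial variables. A \emph{unit affine function} is a function $L(Y)=\nu\cdot y+c$ with $|\nu|=1$, so that $|L|$ is the distance to a $t$-independent hyperplane. We put $r_k=2^{-k}$ and $\pi(y',y_n,s)=(y',s)$.

\subsection{Regular sets and regular graphs}

\begin{definition}\label{defUR}
A non-empty closed set $\Sigma$ is \emph{$d$-regular} if $\sigma=\HH^d|_\Sigma$ satisfies $\sigma(B(X,r))\approx r^d$ for all $X\in\Sigma$ and $r>0$. Such a set has nested partitions $\dd_k$, $k\in\mathbb Z$, into dyadic cubes $Q$ of length $\ell(Q)=r_k$, with centers $X_Q\in Q$ and
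\[
\Sigma\cap B(X_Q,c_1\ell(Q))\subset Q\subset B(X_Q,C_1\ell(Q)),\qquad c_1\le 1\le C_1,
\]
see \cite{Ch} and \cite[Section 2]{B1}. Let $\dd=\bigcup_k\dd_k$. We fix a large constant $\Lambda\ge100C_1$, put $B_Q=B(X_Q,\Lambda\ell(Q))$, and define
\[
\beta(Q)^2=\min_L\ \ell(Q)^{-d-2}\int_{2B_Q}L^2\,d\sigma,
\]
the minimum being over unit affine functions. We say that $\Sigma$ is \emph{parabolic uniformly rectifiable} if $\sum_{Q\subset Q_0}\beta(Q)^2\sigma(Q)\lesssim\sigma(Q_0)$ for all $Q_0\in\dd$.
\end{definition}

Regularity implies that $\beta(Q)\lesssim1$, and that a minimizer $L$ satisfies
\begin{equation}\label{sup}
|L|\lesssim\beta(Q)^{2/(d+2)}\ell(Q)\quad\text{on }\Sigma\cap\tfrac32B_Q.
\end{equation}

A \emph{Lip(1,1/2) graph} is, after a spatial rotation, a set $\{Y:y_n=\psi(\pi Y)\}$ with $\psi$ Lipschitz for the parabolic distance. It is a \emph{regular graph} if the half-order time derivative of $\psi$ belongs to parabolic BMO. We use this condition only through the following result of \cite{H,HLN,HLN1}, in the form given in \cite[Section 4]{B1}.

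\begin{lemma}\label{graph}
A Lip(1,1/2) graph is regular if and only if it is parabolic uniformly rectifiable.
\end{lemma}

If $\psi$ defines a regular graph, then at a.e. $z=(x',t)$ it is differentiable, in the sense that
\begin{equation}\label{diff}
\psi(y',s)=\psi(z)+\nabla\psi(z)\cdot(y'-x')+o(\|(y',s)-z\|).
\end{equation}
Indeed, $\beta(Q)\to0$ along the cubes containing a.e. point. By \eqref{sup}, the oscillation of $\psi$ in time on $B(z,r)$ is then $o(r)$. It remains to apply Rademacher's theorem on each slice.

\subsection{Two lemmas on planes}

\begin{lemma}\label{planes}
Given $\theta,M>0$, let $\eta>0$ be sufficiently small. Let $\mu$ be a measure on a ball $B$ of radius $r$, with $\mu(B)\ge\theta r^d$ and $\mu(B(Y,\eta r))\le M(\eta r)^d$ for $\mu$-a.e. $Y$. If $L,L'$ are unit affine functions, then for one choice of sign
\[
\sup_B|L\mp L'|^2\le C(n,\theta,\eta)\,r^{-d}\int(L^2+L'^2)\,d\mu .
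\]
\end{lemma}

\begin{proof}
Let $e^2=r^{-d}\int(L^2+L'^2)\,d\mu$. The set $G=\{L^2+L'^2\le2e^2/\theta\}$ has measure at least $\theta r^d/2$. The points $Y\in B$ with $y$ within $\eta r$ of a given $(n-2)$-plane have measure at most $CM\eta r^d<\theta r^d/2$, since almost all of them are covered by $C\eta^{1-d}$ of the balls $B(Y,\eta r)$. We can thus choose $Y_1,\dots,Y_n\in G\cap B$ with each $y_j$ at distance at least $\eta r$ from the affine hull of its predecessors. The components of $\nabla L$ and $\nabla L'$ along the hyperplane through $y_1,\dots,y_n$ are $O(e/r)$. Hence $|\nabla L\mp\nabla L'|=O(e/r)$ for one sign. Finally, $L$ and $L'$ are $O(e)$ at $Y_1$.
\end{proof}

For $\tau<t$ we abbreviate $\eps_\tau(X)=\eps(X,\sqrt{t-\tau})$.

\begin{lemma}\label{twopoint}
Suppose that $|x-y|\le M\rho$ and $t-\tau,\,s-\tau\in[\rho^2,4\rho^2]$. If $\nu$ attains the minimum in $\eps_\tau(X)$, then
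\[
|(y-x)\cdot\nu|\le C(n,M)\,\rho\,\big(\eps_\tau(X)+\eps_\tau(Y)\big).
\]
\end{lemma}

\begin{proof}
Let $H_X^\pm$ and $H_Y^\pm$ be the optimal half-spaces, and let $D\subset\RR^n$ be the ball of radius $M\rho$ about $y$. As $\Omega^+$ and $\Omega^-$ are disjoint,
\[
H_X^\pm\cap H_Y^\mp\subset(H_X^\pm\setminus\Omega_\tau^\pm)\cup(H_Y^\mp\setminus\Omega_\tau^\mp).
\]
Both Gaussian densities are at least $c(n,M)\rho^{-n}$ on $D$. So the symmetric difference of $H_X^+$ and $H_Y^+$ has measure at most $C\rho^n(\eps_\tau(X)+\eps_\tau(Y))$ in $D$. But $H_Y^+$ bisects $D$, while $|H_X^+\cap D|$ differs from $|D|/2$ by at least $c\rho^{n-1}|(y-x)\cdot\nu|$.
\end{proof}

Let $\mu\ne0$ be a finite measure on $B=B((x_0,t_0),\rho)$. Choose $X\in B$ and $\tau\in(t_0-3\rho^2,t_0-2\rho^2)$ such that $\eps_\tau(X)^2+\fint\eps_\tau^2\,d\mu$ does not exceed its mean with respect to $d\mu\,d\tau$. Lemma \ref{twopoint} then gives a unit affine function $L$ with
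\begin{equation}\label{beta}
\int_BL^2\,d\mu\lesssim\rho^2\int_B\int_\rho^{2\rho}\eps(Y,r)^2\dr\,d\mu(Y).
\end{equation}

\subsection{Stability of the Friedland--Hayman inequality}

Let $\gamma$ be the standard Gaussian measure on $\RR^n$. For an open set $U$, let $H^1_0(U)$ be the closure of $C_c^\infty(U)$ in $H^1(\gamma)$, and let $\lambda(U)$ be the infimum of $\int|\nabla v|^2d\gamma/\int v^2d\gamma$ over $H_0^1(U)\setminus\{0\}$.

\begin{proposition}\label{stab}
Let $U^\pm\subset\RR^n$ be disjoint open sets. Let $\kappa$ be the infimum of $\|v-\nu\cdot y\|^2_{H^1(\gamma)}$ over unit vectors $\nu$ and functions $v$ whose positive and negative parts satisfy $v_\pm\in H_0^1(U^\pm)$. Then, with absolute constants,
\[
\min_{|\nu|=1}\Big(\sum_\pm\gamma(\{\pm\nu\cdot y>0\}\setminus U^\pm)\Big)^2\lesssim\kappa\approx\min\{1,\lambda(U^+)+\lambda(U^-)-2\}.
\]
\end{proposition}

The proof is in Appendix \ref{app}. Rescaling, we obtain
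\begin{equation}\label{sandwich}
\eps(X,r)^2\lesssim a(X,r)\lesssim\int\big(|\nabla(v-L)|^2+r^{-2}|v-L|^2\big)\,d\gamma_{x,r}
\end{equation}
for every unit affine $L$ with $L(X)=0$ and every Lipschitz function $v$ on $\RR^n$ with $\{\pm v>0\}\subset\Omega^\pm_{t-r^2}$.

\section{Proof of Theorem \ref{T1}}\label{secT1}

Both assertions of the theorem follow from one lemma.

\begin{lemma}\label{main}
There are $\eta,\delta>0$, depending only on $n$, with the following property. Let $0\le\varrho\le1$, and let $\mu$ be a measure on a Borel set $K$ with $\mu(K)\ge4^{-d}$. Suppose that
\begin{enumerate}
\item[(a)] $\varrho\le\|X-Y\|<1$ for distinct $X,Y\in K$;
\item[(b)] $\mu(B(X,r))\le r^d$ for $X\in K$ and $r\ge\eta\varrho$;
\item[(c)] $\int_0^{200}\eps(X,r)^2\,dr/r\le\delta$ for $X\in K$.
\end{enumerate}
Then $\varrho=0$, and $\mu(\Gamma)>0$ for some regular graph $\Gamma$.
\end{lemma}

We shall choose a small $\theta=\theta(n)\le4^{-d}$, then $\eta$ as in Lemma \ref{planes} with $M=1$ and $(2\eta)^d<\theta$, and finally $\delta$. In this section $C$ depends only on $n$, while $C'$ may also depend on $\theta$ and $\eta$.

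\subsection{The stopping time}

We define Borel sets $K=K_0\supset K_1\supset\cdots$. Given $K_k$, let $\NN_k$ be a maximal $r_k$-separated subset of it. For $Z\in\NN_k$, which we regard as labelled by $k$, let $B_Z=B(Z,100r_k)$. Let $L_Z$ be given by \eqref{beta} for $\mu|_{B_Z}$, and put
\[
\beta_Z^2=r_k^{-d-2}\int_{B_Z}L_Z^2\,d\mu .
\]
The set $\NN_0$ has one point, and we choose coordinates in which its plane is $\{y_n=0\}$. We let $K_{k+1}$ consist of the $X\in K_k$ such that
\begin{enumerate}
\item[(S1)] $\sum_{j\le k}\sum_{Z\in\NN_j:\,X\in B_Z}\big(\beta_Z^2+r_j^{-2}L_Z(X)^2\big)\le\delta^{1/2}$;
\item[(S2)] for each $Z\in\NN_k\cap B(X,r_k)$, the plane $\{L_Z=0\}$ has slope at most $1/2$ over $\{y_n=0\}$;
\item[(S3)] $\mu(B(X,r_{k+1}))\ge\theta r_{k+1}^d$.
\end{enumerate}

If $r_k<\varrho\le2r_k$ and $X\in K$, then $\mu(B(X,r_k))=\mu(\{X\})\le(\eta\varrho)^d<\theta r_k^d$. Hence
\begin{equation}\label{empty}
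K_k=\emptyset\quad\text{if }r_k<\varrho .
\end{equation}
In particular, (b) is available at all radii used below. By \eqref{beta}, (c) and bounded overlap,
\begin{equation}\label{total}
\beta_Z^2\le C\delta,\qquad\sum_k\sum_{Z\in\NN_k}\beta_Z^2r_k^d\le C\delta .
\end{equation}

Suppose that $Z\in\NN_j$, $Z'\in\NN_k$, $j\in\{k,k+1\}$ and $\|Z-Z'\|\le50r_k$. Lemma \ref{planes} on $B(Z,r_j)$ shows that $|L_Z\mp L_{Z'}|\le C'(\beta_Z+\beta_{Z'})r_k$ on $B_{Z'}$. By (S2), every plane $\{L_Z=0\}$ is therefore the graph of an affine function $A_Z(y')$ with $|\nabla A_Z|\le1$. For $Z,Z'$ as above,
\begin{equation}\label{compare}
|A_Z-A_{Z'}|\le C'(\beta_Z+\beta_{Z'})r_k\quad\text{on }\pi B_{Z'}.
\end{equation}

We also claim that
\begin{equation}\label{sheet}
X,X'\in K_k,\quad\|\pi X-\pi X'\|\le20r_k\quad\Longrightarrow\quad\|X-X'\|\le50r_k .
\end{equation}
This is clear for $k=0$. Assume it for $k$, and let $X,X'$ satisfy the hypothesis for $k+1$. Take $Z\in\NN_k\cap B(X,r_k)$. Both points lie in $B_Z$, so by (S1) they are within $\delta^{1/4}r_k$ of the graph of $A_Z$. As $|\nabla A_Z|\le 1$, the claim follows.

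\subsection{The graph}

Let $U_k=\bigcup_{Z\in\NN_k}B(\pi Z,3r_k)$. By \eqref{sheet}, the balls $B(\pi Z,4r_k)$, $Z\in\NN_k$, have bounded overlap. Choose smooth $\varphi_Z\ge0$, compactly supported in these balls, with $\sum_{Z\in\NN_k}\varphi_Z=1$ on $U_k$ and with the usual derivative bounds at parabolic scale $r_k$. For $Z\in\NN_{k+1}$, the support of $\varphi_Z$ lies in $U_k$. Set
\[
\psi_0=0,\qquad g_k=\sum_{Z\in\NN_{k+1}}\varphi_Z(A_Z-\psi_k),\qquad\psi_{k+1}=\psi_k+g_k .
\]
Then $\psi_k=\sum_{Z\in\NN_k}\varphi_ZA_Z$ on $U_k$, and consequently
\[
g_k=\sum_{Z\in\NN_{k+1}}\sum_{Z'\in\NN_k}\varphi_Z\varphi_{Z'}(A_Z-A_{Z'}).
\]
Let $\omega_k(z)$ be the largest $\beta_Z$ with $Z\in\NN_j$, $j\in\{k,k+1\}$ and $\|\pi Z-z\|\le10r_j$, or zero if there is no such $Z$. By \eqref{compare} and \eqref{sheet},
\begin{equation}\label{gk}
r_k^{-1}|g_k|+|\nabla g_k|+r_k|\nabla^2g_k|+r_k|\partial_tg_k|\le C'\omega_k(z)\quad\text{on }B(z,r_k).
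\end{equation}
Moreover,
\begin{equation}\label{omega}
\sum_k\|\omega_k\|_2^2\le C\delta,\qquad\sup_z\sum_k\omega_k(z)^2\le C\delta^{1/2}.
\end{equation}
The first bound is \eqref{total}. For the second, suppose that $Z\in\NN_m$ and $\|\pi Z-z\|\le10r_m$. If $j<m$, $Z'\in\NN_j$ and $\|\pi Z'-z\|\le10r_j$, then $Z\in B_{Z'}$ by \eqref{sheet}. Thus (S1) for $Z$ bounds the sum of all such $\beta_{Z'}^2$, and \eqref{total} bounds the terms of generation $m$.

By \eqref{gk}, $\psi_k$ converges uniformly to a compactly supported function $\psi$. On $U_k$ we have $|\nabla\psi_k|\le1+C'\delta^{1/2}$, by \eqref{compare}. The sets $U_k$ decrease and $g_k$ is supported in $U_k$, so $|\nabla\psi_k|\le2$ everywhere. Also,
\[
|\psi(y',s)-\psi(y',t)|\le C'\delta^{1/2}\sum_k\min\{r_k,|s-t|/r_k\}\le|s-t|^{1/2}.
\]
So the graph $\Gamma$ of $\psi$ is a Lip(1,1/2) graph with constant at most $3$.

To see that $\Gamma$ is regular, fix $z$ and $m\in\mathbb Z$. Let $A(y')$ be the first order spatial Taylor polynomial at $z$ of $\sum_{0\le k\le m}g_k$. By \eqref{gk} and the Cauchy--Schwarz inequality,
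\[
r_m^{-2}\fint_{B(z,r_m)}|\psi-A|^2\le C'\sum_{k\le m}2^{k-m}\omega_k(z)^2+C'\sum_{k>m}2^{m-k}\fint_{B(z,r_m)}\omega_k^2 .
\]
Integrate in $z$ over a ball of radius $R$ and sum over $r_m\le R$. By \eqref{omega}, the result is at most $C'R^d$. Hence $\Gamma$ is parabolic uniformly rectifiable, and it is regular by Lemma \ref{graph}.

Finally, if $X\in K_k$ and $Z\in\NN_k\cap B(X,r_k)$, then \eqref{compare} and \eqref{gk} give
\begin{equation}\label{close}
|\psi-A_Z|\le C'\delta^{1/2}r_k\quad\text{on }B(\pi X,r_k).
\end{equation}
Together with (S1), this shows that $\bigcap_kK_k\subset\Gamma$.

\subsection{The stopped points}

For $X\in K_k\setminus K_{k+1}$, put $r(X)=r_k$. We classify these points by the first condition that fails.

\smallskip
\noindent{\bf Case 1}: (S1) fails. By \eqref{total}, the integral with respect to $\mu$ of the full sum in (S1) is at most $C\delta$. So these points have measure at most $C\delta^{1/2}$.

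\smallskip
\noindent{\bf Case 2}: (S2) fails. This cannot happen if $n=1$. By \eqref{close} and the divergence theorem, the mean of $\nabla\psi$ over $B(\pi X,r(X))$ has length at least $1/4$. Select, in order of decreasing radius, a maximal disjoint family of these balls, corresponding to points $X_i$. By \eqref{sheet}, every point in Case 2 is within $50r(X_i)$ of some $X_i$. So these points have measure at most $C\sum_ir(X_i)^d\le C\|\nabla\psi\|_2^2$. For $j\le k$,
\[
|\langle\nabla g_j,\nabla g_k\rangle|=|\langle\Delta g_j,g_k\rangle|\le C'2^{j-k}\|\omega_j\|_2\|\omega_k\|_2 ,
\]
and hence $\|\nabla\psi\|_2^2\le C'\delta$.

\smallskip
\noindent{\bf Case 3}: only (S3) fails. By (S1) and \eqref{close}, $B(X,r(X)/4)$ contains the part of $\Gamma$ over $B(\pi X,r(X)/100)$. Select a maximal disjoint family $B(X_i,r(X_i)/4)$ in order of decreasing radius. The balls $B(\pi X_i,r(X_i)/100)$ are then disjoint, so $\sum_ir(X_i)^d\le C$. The balls $B(X_i,r(X_i)/2)$ cover the points in Case 3, which therefore have measure at most $C\theta$.

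\smallskip
Choosing $\theta$ and then $\delta$ small, we find that $\mu(\bigcap_kK_k)>0$. In view of \eqref{empty}, Lemma \ref{main} is proved.

\subsection{Completing the proof}

Let $G$ be the set of points in a ball of radius $R'=10^{-4}R$ at which $\int_0^R\eps^2\,dr/r\le\delta$. Let $F\subset G$ be non-empty and $\varrho$-separated, where $0<\varrho<R'$. Let $\mu_0$ give mass $\varrho^d$ to each point of $F$, and put
\[
\Theta=\sup\{\rho^{-d}\mu_0(B(X,\rho)):X\in F,\ \rho\ge\varrho\}.
\]
Choose $X\in F$ and $\rho\in[\varrho,3R']$ for which the quotient is at least $\Theta/2$. If $\Theta\ge\eta^{-d}$, then $\Theta^{-1}\mu_0|_{B(X,\rho)}$, rescaled so that $2\rho$ becomes $1$, satisfies the hypotheses of Lemma \ref{main} with positive separation. This is impossible. Hence $\Theta<\eta^{-d}$ and $\#F\lesssim(R/\varrho)^d$, which proves the covering estimate.

The covering estimate, applied in smaller balls, gives $\HH^d(G\cap B(X,\rho))\lesssim\rho^d$ for all $X$ and $\rho$. As $\HH^d(G)<\infty$, we can remove countably many regular graphs from $G$ so that the remainder $G'$ meets each regular graph in a null set. If $\HH^d(G')>0$, repeat the above normalization with $\mu_0=\HH^d|_{G'}$ and $\varrho=0$. Now $0<\Theta<\infty$, and Lemma \ref{main} gives a contradiction. So $G$ is parabolic rectifiable. Countably many such sets $G$ cover the set in Theorem \ref{T1}, and the proof is complete.

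\section{Applications to parabolic uniform rectifiability}\label{secUR}

In this section $\Omega^\pm$ are disjoint open sets and $\Sigma=\RR^{n+1}\setminus(\Omega^+\cup\Omega^-)$ is $d$-regular. A connected set which misses $\Sigma$ lies in one of the two \emph{phases} $\Omega^\pm$.

\subsection{Split cubes}

\begin{definition}
A cube $Q$ is \emph{split} if some minimizer $L_Q$ for $\beta(Q)$ satisfies
\[
\{Y\in\tfrac32B_Q:\pm L_Q(Y)>\ell(Q)/10\}\subset\Omega^\pm .
\]
In that case we put $\alpha(Q)=\beta(Q)$. Otherwise we let $L_Q$ be any minimizer and put $\alpha(Q)=\beta(Q)+1$. We also set
\[
b(Q)^2=\ell(Q)^{-d}\int_{2B_Q}\int_{\ell(Q)}^{4\Lambda\ell(Q)}b(Y,r)^2\dr\,d\sigma(Y).
\]
\end{definition}

Let $\vartheta>0$ be small. If $\beta(Q)$ is small enough, then by \eqref{sup} each of the two convex sets $\frac32B_Q\cap\{\pm L_Q>\vartheta\ell(Q)\}$ lies in a single phase. If the phases differ, $Q$ is split. If they agree, then, since $\Lambda$ is large, $b(Y,r)\ge1/2$ for $Y\in B(X_Q,\ell(Q))$ and $\ell(Q)<r<2\ell(Q)$. This second alternative is also incompatible with corkscrews, if $\vartheta$ is small enough. Thus
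\begin{equation}\label{alpha}
\alpha(Q)\lesssim\beta(Q)+b(Q),\qquad\text{and }\alpha(Q)\lesssim\beta(Q)\text{ under Theorem \ref{T2}(i)}.
\end{equation}

Call $Q,Q'$ \emph{neighbors} if their lengths differ by a factor of at most $4$ and $\|X_Q-X_{Q'}\|\le10C_1\max\{\ell(Q),\ell(Q')\}$. For neighbors,
\begin{equation}\label{nbr}
|L_Q(Y)-L_{Q'}(Y)|\lesssim(\alpha(Q)+\alpha(Q'))\,(\ell(Q)+\|Y-X_Q\|)\quad\text{for all }Y.
\end{equation}
This is trivial unless $\alpha(Q)+\alpha(Q')$ is small. In that case it follows from Lemma \ref{planes}, and the opposite sign is excluded because both cubes are split.

\subsection{An upper bound for the deficit}

Let
\[
W_Q=\{Y\in B(X_Q,5C_1\ell(Q)):\ell(Q)/2<\dist(Y,\Sigma)<2\ell(Q)\}.
\]
These sets cover $\RR^{n+1}\setminus\Sigma$ with bounded overlap, and two of them meet only if the cubes are neighbors. For use in Section \ref{sectan}, we allow a second pair of open sets in the next statement.

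\begin{proposition}\label{upper}
Let $\tilde a$ be the coefficient $a$ of a pair of disjoint open sets $\widetilde\Omega^\pm$. Let $\F\subset\dd$ be such that $W_Q\cap\Omega^\pm\subset\widetilde\Omega^\pm$ for $Q\notin\F$. If $R=r_{k_0}$ and $K\subset\Sigma$ is a Borel set contained in a ball of radius $R$, then
\[
\int_K\int_0^R\tilde a(X,r)\dr\,d\sigma(X)\lesssim R^d+\sum_{\substack{Q\cap K\ne\emptyset\\ \ell(Q)\le R}}\big(\alpha(Q)^2+1_\F(Q)\big)\sigma(Q).
\]
\end{proposition}

\begin{proof}
Put $\tilde\alpha=\alpha+1_\F$. For $Z\in\Sigma$, let $Q_j(Z)$ be the cube of $\dd_j$ containing $Z$, and let $\alpha_j(Z)$ be the sum of $\tilde\alpha$ over the neighbors of $Q_j(Z)$. Take a partition of unity $\varphi_Q$ on $\RR^{n+1}\setminus\Sigma$, subordinate to the $W_Q$, with $|\nabla\varphi_Q|\lesssim1/\ell(Q)$. Set
\[
V=\sum_{Q\text{ split},\ Q\notin\F}\varphi_QL_Q ,
\]
and $V=0$ on $\Sigma$. This function is Lipschitz in space.

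If $Q$ is split, then $|L_Q|>\ell(Q)/10$ on $W_Q$. Otherwise a segment of length $\ell(Q)/2$, centered at a point of $W_Q$, would join the two phases without meeting $\Sigma$. It follows that $\{\pm V>0\}\subset\widetilde\Omega^\pm$. By \eqref{nbr}, for $Q\in\dd_m$ and $Z\in Q$,
\[
|\nabla(V-L_Q)|+r_m^{-1}|V-L_Q|\lesssim\alpha_m(Z)\quad\text{on }W_Q .
\]

Fix $X\in\Sigma$, and write $L_i=L_{Q_i(X)}$. The set $B(X,r_i)\setminus\Sigma$ is covered by sets $W_Q$ with $Q\in\dd_m$, $m\ge i$, such that the ancestor of $Q$ in $\dd_i$ is a neighbor of $Q_i(X)$. We sum \eqref{nbr} along the ancestors and use $|W_Q|\lesssim r_m\sigma(Q)$. This gives
\begin{multline*}
\fint_{B(X,r_i)}\big(|\nabla(V-L_i)|^2+r_i^{-2}|V-L_i|^2\big)
\lesssim\sum_{m\ge i}2^{i-m}\fint_{B(X,Cr_i)}\Big(\sum_{j=i}^m\alpha_j\Big)^2d\sigma\\
\lesssim\sum_{j\ge i}2^{(i-j)/2}\fint_{B(X,Cr_i)}\alpha_j^2\,d\sigma=:S_i(X).
\end{multline*}
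Note that $\alpha_i(X)^2\lesssim S_i(X)\lesssim1$. Again by \eqref{nbr}, for $i\le k$,
\[
\sup_{B(X,r_i)}|L_i-L_k|\lesssim r_i\sum_{j=i}^k\alpha_j(X),\qquad|L_k(X)|\lesssim\sum_{j\ge k}r_j\alpha_j(X).
\]
Apply \eqref{sandwich} with $v=V(\cdot,t-r^2)$ and $L=L_k-L_k(X)$, and integrate over $r_{k+1}<r<r_k$. Splitting into dyadic annuli and using the Gaussian decay, we obtain
\[
\int_{r_{k+1}}^{r_k}\tilde a(X,r)\dr\lesssim\sum_{i\in\mathbb Z}2^{-|i-k|}S_i(X).
\]
Hence $\int_0^R\tilde a(X,r)\,dr/r\lesssim1+\sum_{i\ge k_0}S_i(X)$. By Fubini's theorem,
\[
\sum_{i\ge k_0}\int_KS_i\,d\sigma\lesssim\sum_{i\ge k_0}\sum_{j\ge i-2}2^{(i-j)/2}\sum_{\substack{Q\in\dd_j\\ \dist(Q,K)\le Cr_i}}\tilde\alpha(Q)^2\sigma(Q).
\]
The cubes which meet $K$ contribute at most the asserted bound. Each of the other cubes has a fixed proportion of its measure in $\{Z:cr_j\le\dist(Z,K)\le Cr_i\}$. For fixed $Z$, the sum of $2^{(i-j)/2}$ over the pairs $(i,j)$ satisfying these inequalities is bounded. So these cubes contribute at most $CR^d$.
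\end{proof}

\subsection{Flatness from the sizes of the slices}

\begin{proposition}\label{lower}
For every $Q_0\in\dd$ and every $K\subset Q_0$,
\[
\sum_{\substack{Q\subset Q_0\\ Q\cap K\ne\emptyset}}\alpha(Q)^2\sigma(Q)\lesssim T:=\sigma(Q_0)+\sum_{\substack{Q\subset Q_0\\ Q\cap K\ne\emptyset}}b(Q)^2\sigma(Q).
\]
\end{proposition}

We first prove two lemmas. Let $Q^{(j)}$ be the $j$-th ancestor of $Q$, and put
\[
\alpha^*(Q)=\sup_{j\ge0}4^{-j}\alpha(Q^{(j)}).
\]
Let $h=1_{\Omega^+}-1_{\Omega^-}$, and for $s>\tau$ let $u_\tau(Y)=\big(e^{(s-\tau)\Delta}h(\cdot,\tau)\big)(y)$. Then $|u_\tau(Y)|=b(Y,\sqrt{s-\tau})$. Given $Q$, with $X_Q=(x_Q,t_Q)$, put $\rho=2\Lambda\ell(Q)$ and $I_Q=(t_Q-3\rho^2,t_Q-2\rho^2)$. We have
\begin{equation}\label{usmall}
\fint_{I_Q}\int_{2B_Q}u_\tau^2\,d\sigma\,d\tau\lesssim b(Q)^2\rho^d .
\end{equation}

\begin{lemma}[Flatness improves]\label{decay}
There are $\alpha_0>0$ and $m\in\mathbb N$ with the following property. If $\alpha^*(Q)\le\alpha_0$ and $Q=P^{(m)}$, then
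\[
\alpha^*(P)\le\tfrac12\alpha^*(Q)+C\max_{0\le j\le m}b(P^{(j)}).
\]
\end{lemma}

\begin{proof}
We first observe that every cube $Q$ satisfies
\begin{equation}\label{volume}
\int_{B_Q}|h-\sgn L_Q|\,dY\lesssim\alpha(Q)\ell(Q)^{n+2}.
\end{equation}
We may assume that $Q$ is split. Suppose that $Y\in B_Q\setminus\Omega^+$ and $L_Q(Y)=\xi>0$. Moving from $Y$ in the direction $\nabla L_Q$, we meet $\Sigma\cap2B_Q$ at a point where $L_Q\ge\xi$. Projection along $\nabla L_Q$ does not increase $\HH^d$. So the set of such $Y$ has measure at most $C\sigma(2B_Q\cap\{L_Q\ge\xi\})$ in the hyperplane $\{L_Q=\xi\}$. Integrating in $\xi$, and treating $\Omega^-$ in the same way, we bound the left side of \eqref{volume} by $C\int_{2B_Q}|L_Q|\,d\sigma$. This proves \eqref{volume}.

Applying \eqref{volume} to the ancestors of $Q$, and using \eqref{nbr}, we get
\begin{equation}\label{tails}
\int_{B(X_Q,2^j\rho)}|h-\sgn L_Q|\,dY\lesssim2^{Cj}\alpha^*(Q)\rho^{n+2},\qquad j\ge0 .
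\end{equation}
Let $u=\fint_{I_Q}u_\tau\,d\tau$, and define $u^0$ in the same way with $\sgn L_Q$ in place of $h$. Explicitly,
\[
u^0(Y)=\fint_{I_Q}\operatorname{erf}\Big(\frac{L_Q(Y)}{2\sqrt{s-\tau}}\Big)\,d\tau=p(Y)L_Q(Y).
\]
On $2B_Q$ we have $s-\tau\approx\rho^2$ and $|L_Q|\lesssim\rho$. So $\rho p\approx1$ there, and $\rho p$ is smooth at scale $\rho$. By \eqref{tails} and the Gaussian decay of the derivatives of the heat kernel, $f=(u-u^0)/p$ satisfies
\[
|\nabla f|+\rho|\nabla^2f|+\rho|\partial_sf|\lesssim\alpha^*(Q),\qquad|L_Q+f|=|u|/p\lesssim\rho|u|\qquad\text{on }2B_Q .
\]

Let $Q'\subset Q$ have length $2^{-i}\ell(Q)$. Let $L'$ be the sum of $L_Q$ and the first order spatial Taylor polynomial of $f$ at $X_{Q'}$. If $\alpha_0$ is small, then $|\nabla L'|\ge1/2$. On $2B_{Q'}\subset2B_Q$ we have $|L'|\lesssim\rho|u|+4^{-i}\alpha^*(Q)\rho$. By \eqref{usmall},
\[
\beta(Q')\le C2^{-i}\alpha^*(Q)+C(i)\,b(Q),
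\]
where $C$ does not depend on $i$. We use this and \eqref{alpha} for $Q'=P^{(j)}$, $j\le m$. For $j>m$ we have $4^{-j}\alpha(P^{(j)})\le4^{-m}\alpha^*(Q)$. Hence
\[
\alpha^*(P)\le C2^{-m}\alpha^*(Q)+C(m)\max_{j\le m}b(P^{(j)}),
\]
and it remains to take $m$ large.
\end{proof}

\begin{lemma}[Flat cubes exist]\label{start}
There is $N\in\mathbb N$ with the following property. Suppose that $b(P)\le1/N$ for all $P\subset Q$ with $\ell(P)\ge2^{-Nm}\ell(Q)$. Then $\alpha^*(P)\le\alpha_0$ for some $P\subset Q$ with $\ell(P)=2^{-km}\ell(Q)$, $1\le k\le N$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $\Omega_N^\pm$, $\Sigma_N$, $Q_N$ for all $N$, with uniform regularity constants. We normalize so that $\ell(Q_N)=1$ and $X_{Q_N}=0$.

By regularity, the $\vartheta$-neighborhood of $\Sigma_N$ has Lebesgue measure $O(\vartheta)$ in $B(0,2\rho)$. So if $\vartheta$ is small, then for at least half of the times $\tau\in I_{Q_N}$ the function $h_N(\cdot,\tau)$ is identically $1$ or identically $-1$ on a ball of radius $\vartheta$ centered in $\{|y|<1\}$. By \eqref{usmall} we can choose such a time $\tau_N$ for which the corresponding functions $u_N=u_{\tau_N}$ satisfy $\int_{B(0,\rho)}u_N^2\,d\sigma_N\to0$.

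Pass to a subsequence along which $\tau_N\to\tau$, $h_N(\cdot,\tau_N)\to h_\infty$ weakly$^*$ in $L^\infty$, and $\Sigma_N\to S$ locally in the Hausdorff distance. Then $h_\infty\ne0$ and $0\in S$. The functions $u_N$ are uniformly Lipschitz on $B(0,\rho)$, and they converge there to $u=e^{(s-\tau)\Delta}h_\infty$. By lower regularity, $u=0$ on $S\cap B(0,1)$.

For each $s>\tau$ the function $u(\cdot,s)$ is real analytic. It is not identically zero, since the Fourier transform of a Gaussian has no zeros. So $u$ has a finite spatial order of vanishing at each point. Choose $Y\in S\cap B(0,c_1)$ at which this order is smallest, say $q\ge1$. Some spatial derivative $v$ of $u$ of order $q-1$ has $\nabla v(Y)\ne0$, and $v=0$ on all of $S\cap B(0,c_1)$. Therefore $S\cap B(Y,r)$ lies within $O(r^2)$ of a fixed $t$-independent hyperplane as $r\to0$.

Take $Y_N\in\Sigma_N$ with $Y_N\to Y$. For fixed $k$, let $P_N$ be the cube of length $2^{-km}$ containing $Y_N$. It lies in $Q_N$ for large $N$. By \eqref{alpha} and the bound $\alpha\lesssim1$,
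\[
\limsup_{N\to\infty}\alpha(P_N^{(j)})\le M\,2^{j-km}\quad\text{for each }j\ge0,
\]
where $M$ does not depend on $j$ or $k$. Hence $\limsup_N\alpha^*(P_N)\le M2^{-km}$. For large $k$ this is less than $\alpha_0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Let $\mathcal S$ be the tree of cubes $Q\subset Q_0$ which meet $K$ and have length $2^{-km}\ell(Q_0)$ for some integer $k\ge0$. Call $Q\in\mathcal S$ \emph{flat} if $\alpha^*(Q)\le\alpha_0$. An \emph{entry} is a flat cube whose parent in $\mathcal S$ is not flat. An \emph{exit} is a non-flat cube whose parent in $\mathcal S$ is flat.

By Lemma \ref{decay}, an exit $P$ has $\max_{j\le m}b(P^{(j)})\gtrsim1$. So the measures of the exits sum to at most $CT$. Entries and exits alternate along each branch of $\mathcal S$, so the same bound holds for the entries.

By Lemma \ref{start}, each non-flat $Q\in\mathcal S$ contains, within $Nm$ generations, one of the following: a maximal subcube of $Q_0$ which misses $K$, a cube $P$ which meets $K$ and has $b(P)>1/N$, or an entry. Cubes of the first kind are disjoint. Hence the measures of the non-flat cubes sum to at most $CT$.

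If $Q$ is the parent of $P$ in $\mathcal S$, then Lemma \ref{decay} gives
\[
\alpha^*(P)^2\le\tfrac12\alpha^*(Q)^2+C\max_{j\le m}b(P^{(j)})^2+C\,1_{\{Q\text{ not flat}\}}.
\]
Multiply by $\sigma(P)$, sum over finitely many generations, and absorb the first term. In the limit, $\sum_{P\in\mathcal S}\alpha^*(P)^2\sigma(P)\lesssim T$. Finally, each $Q\subset Q_0$ meeting $K$ contains some $P\in\mathcal S$ within $m$ generations, and $\alpha(Q)\le4^m\alpha^*(P)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
That (i) implies (ii) follows from \eqref{alpha} and Proposition \ref{upper}, with $\widetilde\Omega^\pm=\Omega^\pm$ and $\F=\emptyset$. Since $b^2\lesssim\eps^2\lesssim a$, (ii) implies (iii) and (iii) implies (iv). Assume (iv). Proposition \ref{lower} with $K=Q_0$ gives $\sum_{Q\subset Q_0}\alpha(Q)^2\sigma(Q)\lesssim\sigma(Q_0)$. As $\beta\le\alpha$, the set $\Sigma$ is parabolic uniformly rectifiable. The same bound shows that every cube contains a split cube of comparable length. This provides the two balls in (i).
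\end{proof}

\section{Tangent points}\label{sectan}

We now prove Theorem \ref{T3}. The implications from (ii) to (iii) and from (iii) to (iv) hold pointwise. On a Lip(1,1/2) graph, $\HH^d$ is comparable to the Lebesgue measure of the projection, and we use density points with respect to parabolic balls.

\subsection{Proof that (i) implies (ii)}

We may assume that $E$ consists of tangent points and lies on a regular graph $\Gamma=\{y_n=\psi\}$. Tangent points belong to neither phase. So if the normal at $X\in E$ had $\nu_n=0$, then $\pi E$ would have density zero at $\pi X$. Thus $\nu_n\ne0$ a.e. on $E$. It follows that almost all of $E$ is covered by countably many compact sets $K\subset\Gamma$ such that, for some $M$, $R>0$ and possibly after exchanging the phases,
\begin{equation}\label{cones}
\{Y\in B(X,R):\pm(y_n-x_n)>M\|\pi Y-\pi X\|\}\subset\Omega^\pm\quad\text{for all }X\in K.
\end{equation}

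We apply Proposition \ref{upper} to the two sides of $\Sigma=\Gamma$, with the given open sets in the role of $\widetilde\Omega^\pm$ and with $\F$ as small as possible. The sum involving $\alpha$ is finite by Lemma \ref{graph} and \eqref{alpha}. Let $Q$ be a small cube which meets $K$. By \eqref{cones}, $Q\notin\F$ unless some point of $\Gamma\cap CB_Q$ is at distance at least $c\ell(Q)$ from $K$. So for $Q\in\F$,
\[
\sigma(Q)\lesssim\sigma\big(\{Z\in2CB_Q:\dist(Z,K)\approx\ell(Q)\}\big).
\]
The sets on the right have bounded overlap, so the sum over $\F$ is also finite. Hence $\int_0^1a\,dr/r<\infty$ a.e. on $K$.

\subsection{Proof that (iii) and \eqref{thick} imply (i)}

By Theorem \ref{T1}, $E$ is parabolic rectifiable. It suffices to find tangents a.e. on a compact subset $K$ of a regular graph $\{y_n=\psi\}$ on which $\int_0^1\eps^2\,dr/r$ is bounded.

For $X\in K$, let $J_k(X)$ be the set of $Y\in K$ with $|y'-x'|<r_k$ and $r_k^2<s-t<4r_k^2$. These points look back at the slice through $X$. Put
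\[
f_k(X)=r_k^{-d}\int_{J_k(X)}\eps_t(Y)^2\,d\HH^d(Y).
\]
By Fubini's theorem, $\sum_{k\ge1}\int_Kf_k\,d\HH^d<\infty$. So at a.e. $X\in K$ we have $f_k(X)\to0$, \eqref{diff} holds at $\pi X$, and $\pi K$ has density one at $\pi X$.

Fix such an $X$. Outside a subset of $J_k(X)$ of measure $o(r_k^d)$, we have $\eps_t(Y)=o(1)$. Choose one of the remaining points, $Y_0$. By Lemma \ref{twopoint}, the spatial parts of all the remaining points lie within $o(r_k)$ of the optimal hyperplane for $\eps_t(Y_0)$. They also approximate, within $o(r_k)$, the part of the spatial tangent plane of the graph at $X$ which lies over $\{|y'-x'|<r_k\}$. So the two hyperplanes agree up to $o(r_k)$ on $\{|y-x|<r_k\}$. Define
\[
\mathcal B^{\,o}=\bigcup_\pm\{Y\notin\Omega^\pm:\pm o\,(y_n-\psi(\pi Y))>0\},\qquad o\in\{1,-1\}.
\]
We have shown that there are signs $o_k$ for which
\begin{equation}\label{slice}
r_k^{-n}\big|\{y:|y-x|<r_k,\ (y,t)\in\mathcal B^{\,o_k}\}\big|\to0 .
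\end{equation}
Comparing consecutive scales, we see that $o_k$ is eventually constant.

By Egorov's theorem, we may pass to a subset $K'$ on which this constant is fixed, say equal to $1$, and \eqref{slice} holds uniformly. Let $X\in K'$ be such that $\pi X$ is a density point of $\pi K'$. Apart from a set of times of measure $o(r^2)$, every slice of $B(X,r)$ is within $Cr$ of a point of $K'$ with the same time coordinate. Hence $|\mathcal B^{\,1}\cap B(X,r)|=o(r^{n+2})$.

Let $\nu$ be the upward normal to the graph at $X$. Suppose that $Y\notin\Omega^\pm$ and $\pm(y-x)\cdot\nu>\vartheta r$, where $r=\|Y-X\|$ is small. By \eqref{diff}, $B(Y,\vartheta r/2)\setminus\Omega^\pm\subset\mathcal B^{\,1}$. For small $r$ this contradicts \eqref{thick}. Thus $X$ is a tangent point.

\subsection{Proof that (iv) implies (i) for regular boundaries}

Let $G\subset E$ be a Borel set on which $\int_0^1b^2\,dr/r$ is bounded. Let $K\subset G$ be compact and such that $\sigma(G\cap B(X,r))\ge\sigma(B(X,r))/2$ for all $X\in K$ and all $r$ below a fixed threshold. Countably many such sets $K$ cover almost all of $E$.

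Let $Q$ be a cube of small length $\ell$ which meets $K$, and write $D(Y)=\dist(Y,K)$. Suppose that $Y\in\Sigma\cap2B_Q$ and $\ell^2<s-\tau<16\Lambda^2\ell^2$. The function $u_\tau$ is bounded by $1$, and it is $C/\ell$-Lipschitz on $B(Y,\ell/2)$. If $D(Y)\le\ell/10$, we compare $u_\tau(Y)$ with its mean over $G\cap B(Y,r)$, where $r\downarrow2D(Y)$. In all cases we find that
\[
|u_\tau(Y)|\lesssim\mathcal M\big(u_\tau1_{G\cap3B_Q\cap\{\ell^2/2<s-\tau<C\ell^2\}}\big)(Y)+D(Y)/\ell,
\]
where $\mathcal M$ is the Hardy--Littlewood maximal operator of $\sigma$. Therefore
\[
b(Q)^2\sigma(Q)\lesssim\int_{G\cap3B_Q}\int_{\ell/2}^{C\ell}b(Y,r)^2\dr\,d\sigma(Y)+\int_{2B_Q}(D/\ell)^2\,d\sigma .
\]
Since $D\lesssim\ell$ on $2B_Q$, the right side is summable over the small cubes which meet $K$. By Proposition \ref{lower}, so is $\alpha(Q)^2\sigma(Q)$. Proposition \ref{upper} now gives (ii) on $K$, and $K$ is parabolic rectifiable by Theorem \ref{T1}.

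For a.e. $X\in K$ we have $\alpha(Q)\to0$ along the cubes containing $X$. These cubes are eventually split, and by \eqref{sup} the sets $B_Q\cap\{\pm L_Q>o(\ell(Q))\}$ lie in $\Omega^\pm$. We may also assume that $X$ is a density point of $K\cap\Gamma$ in a regular graph $\Gamma$, and that \eqref{diff} holds there. Then the planes $\{L_Q=0\}$, rescaled about $X$, converge to the tangent plane of $\Gamma$. By \eqref{nbr}, their orientations are eventually constant. So $X$ is a tangent point, and Theorem \ref{T3} is proved.

\medskip
We end with an example, in the spirit of \cite{LS} and \cite[Section 4]{B1}. It shows that rectifiability cannot be omitted from Theorem \ref{T3}(i), although in Euclidean space it is automatic.

\begin{observation}\label{obs}
There is a Lip(1,1/2) graph such that, for its two sides $\Omega^\pm$, every point $X$ of the graph is a tangent point and satisfies $\int_0^1b(X,r)^2\,dr/r=\infty$.
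\end{observation}

Take $\psi(t)=\sum_{k\ge1}k^{-1/2}N^{-k}\cos(N^{2k}t)$ with $N$ large. Then $\psi(s)-\psi(t)=o(|s-t|^{1/2})$, so all points are tangent points, and $b(X,r)\approx|\psi(t)-\psi(t-r^2)|/r$. Choose a complex $\phi\in C_c^\infty((1,2))$ with $\int\phi=\int\phi(\xi)e^{i\xi}d\xi=0$ and $\int\phi(\xi)e^{-i\xi}d\xi=1$. Consider
\[
N^k\int\big(\psi(t-N^{-2k}\xi)-\psi(t)\big)\phi(\xi)\,d\xi .
\]
The $k$-th term of the series contributes a number of modulus $k^{-1/2}/2$. The $j$-th term, $j\ne k$, contributes $O(j^{-1/2}N^{-|j-k|})$. So the integral of $b^2\,dr/r$ over $(N^{-k},2N^{-k})$ is at least $c/k$, and the sum over $k$ diverges.

\appendix
\section{Proof of Proposition \ref{stab}}\label{app}

All integrals are with respect to $\gamma$, and $\|\cdot\|$ denotes the norm of $H^1(\gamma)$. We write $\lambda^\pm=\lambda(U^\pm)$, $D=\lambda^++\lambda^--2$ and
\[
\mathcal E(f,g)=\int(\nabla f\cdot\nabla g-fg).
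\]
If $L=\nu\cdot y$, then $\mathcal E(L,\cdot)=0$. Taking $v=0$ shows that $\kappa\le2$.

We use two known facts. Let $F(\xi)=\lambda(\{y_n>\xi\})$. First, $\lambda(U)\ge F(\xi)$ whenever $\gamma(U)=\gamma(\{y_n>\xi\})$, by Ehrhard's inequality \cite{E}. Second, $F$ is increasing and convex, and
\begin{equation}\label{BKP}
F(\xi)=1+\sqrt{2/\pi}\,\xi+\tfrac2\pi(1-\log2)\,\xi^2+O(\xi^3).
\end{equation}
The convexity is due to Beckner, Kenig and Pipher, see \cite[Chapter 12]{CS} and \cite{Ko}. To check \eqref{BKP}, note that the eigenfunction is $e^{y^2/4}D_\lambda(y)$, where $\lambda=F(\xi)$ and $D_\lambda$ is the parabolic cylinder function. Its vanishing at $\xi$ gives
\[
\xi=-\frac{D_\lambda(0)}{D_\lambda'(0)}+O(\xi^3)=\frac{\Gamma(-\lambda/2)}{\sqrt2\,\Gamma((1-\lambda)/2)}+O(\xi^3),
\]
and one expands at $\lambda=1$.

\smallskip
\noindent{\bf Step 1}: $\kappa\lesssim\min\{1,D\}$. We may assume that $D$ is less than a small constant. Define $\xi^\pm$ by $\gamma(U^\pm)=\gamma(\{y_n>\xi^\pm\})$. Then $\xi^++\xi^-\ge0$, and so
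\[
D\ge F(\xi^\pm)+F(-\xi^\pm)-2\gtrsim\min\{1,(\xi^\pm)^2\}.
\]
Thus $D\ge0$ and $\lambda^\pm\ge1-C\sqrt D$. It follows that $|\lambda^\pm-1|\lesssim\sqrt D$.

Let $u^\pm\ge0$ be first eigenfunctions, normalized in $L^2$. Choose $c_\pm>0$ with $c_+^2+c_-^2=1$ such that $v=c_+u^+-c_-u^-$ has mean zero. Then
\[
q:=\mathcal E(v,v)=\tfrac12D+\tfrac12(c_+^2-c_-^2)(\lambda^+-\lambda^-).
\]
Expand $v$ in Hermite polynomials. Its part $w$ of degree at least two satisfies $\|w\|^2\le3q$. As $\int v^2=1$, we have $\|v-L\|^2\lesssim q$ for some $L=\nu\cdot y$, $|\nu|=1$. Since $\int L|L|=0$,
\[
|c_+^2-c_-^2|=\Big|\int v|v|\Big|\lesssim\sqrt q .
\]
Hence $q\le D/2+C\sqrt{qD}$, and $\kappa\lesssim q\lesssim D$.

\smallskip
\noindent{\bf Step 2}: $\min\{1,D\}\lesssim\kappa$. Let $v=L+\phi$ be a competitor for $\kappa$. We may assume that $\|\phi\|$ is small. Then
\[
\int v_\pm^2=\tfrac12+O(\|\phi\|),\qquad\mathcal E(v_\pm,v_\pm)=\pm\mathcal E(v,v_\pm)=\pm\mathcal E(\phi,v_\pm)=O(\|\phi\|).
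\]
Also $\mathcal E(v_+,v_+)+\mathcal E(v_-,v_-)=\mathcal E(\phi,\phi)$. Therefore
\[
D\le\sum_\pm\frac{\mathcal E(v_\pm,v_\pm)}{\int v_\pm^2}=2\mathcal E(\phi,\phi)+O(\|\phi\|^2)\lesssim\|\phi\|^2 .
\]

\smallskip
\noindent{\bf Step 3}: the measure estimate. Let $v=y_n+\phi$ be a competitor with $\|\phi\|\le2$. Up to null sets, $\{\pm y_n>0\}\setminus U^\pm\subset\{|y_n|\le|\phi|\}$. The part of the latter set where $|y_n|>1$ has measure at most $\|\phi\|^2$. Let $M(y')$ be the one-dimensional Gaussian $H^1$ norm of $\phi(y',\cdot)$. For $|y_n|\le1$, the Sobolev inequality gives $|\phi(y',y_n)|\lesssim M(y')$. So the remaining part has measure at most $C\int M\lesssim\|\phi\|$. This completes the proof.

\end{document}
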